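# Strongly explicit near-fully X-Ramanujan graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** O'Donnell and Wu derandomized the Bordenave–Collins theorem, constructing in time poly(N) permutations of about N points whose matrix polynomials have nearly the free spectrum. We construct such permutations on exactly N points so that the image of any point is computable deterministically in O(log N (log log N)²) bit operations. One sequence works for all matrix polynomials, with error tending to zero. In particular, we obtain strongly explicit near-Ramanujan graphs of every degree and every large admissible size, and strongly explicit near-Ramanujan lifts of every base graph.

## 1. Introduction

Fix $\Gamma=\mathbb Z_2^{*d_1}*\mathbb Z^{*d_2}$. Its *letters* are the $d=d_1+2d_2$ generators and their inverses. We assume $d\ge3$, since unused generators can always be added. Call $N$ *admissible* if $N$ is even or $d_1=0$.

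A *matrix polynomial* is a finite sum $p=\sum_{w\in\Gamma}a_ww$ with $a_w\in\mathbb C^{r\times r}$. For a unitary representation $\pi$, put $\pi(p)=\sum\pi(w)\otimes a_w$. Let $\lambda$ be the regular representation. For a finite $\Gamma$-set $X$, let $\pi_X$ be the permutation representation and $\pi_X^0$ its restriction to the orthogonal complement of the constants.

### Previous results

The one deep result we use is the following.

**Theorem (Bordenave–Collins [BC, Theorem 3]).** Let the generators of $\Gamma$ act on a set $X$ of even size $n$ independently, the involutions as uniform perfect matchings and the others as uniform permutations. Then $\|\pi^0_X(f)\|\to\|\lambda(f)\|$ in probability as $n\to\infty$, for every $f\in\mathbb C\Gamma$.

O'Donnell and Wu [OW] gave a deterministic version. Fix $\varepsilon>0$ and bounds on the degree, coefficient dimension and coefficient norms of a self-adjoint $p$. Their algorithm builds an action on $N+o(N)$ points for which the spectra of $\pi^0(p)$ and $\lambda(p)$ are $\varepsilon$-close in Hausdorff distance. It takes time $N^C$, with $C$ depending on all these parameters.

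For the adjacency matrix of a $d$-regular graph, more is known in time poly(N):

- the bound $2\sqrt{d-1}+\varepsilon$ [MOP], in every admissible size [Al], and for abelian lifts [JMOPT];
- exactly Ramanujan graphs, both bipartite [Co] and, by a recent preprint, nonbipartite [OAI];
- near-Ramanujan graphs and lifts of at least polylogarithmic degree [WLZ].

A construction is *strongly explicit* if neighbours are computable deterministically in time polylog(N). Here much less is known. Arithmetic constructions give Ramanujan graphs when $d-1$ is a prime power [LPS, Mar, Mor, KPV]. For general $d$, the bounds $d^{1/2+o_d(1)}$ [BT] and $(2+o_d(1))\sqrt d$ [Al] are sharp only as $d\to\infty$. The locally computable constructions in [MOP, OW, Ca] need a random seed and may fail. See [KPV, §1.3] for a current comparison.

To my knowledge, no strongly explicit construction was known to reach $2\sqrt{d-1}+\varepsilon$ in every degree, let alone to handle all matrix polynomials.

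### New results

**Theorem 1.** There are actions $G_N$ of $\Gamma$ on $\{0,\dots,N-1\}$, one for each admissible $N$, with the following properties.

1. A deterministic algorithm, given $N$, a point $v$ and a letter $s$, outputs $sv$ in $O_\Gamma(\log N\,(\log\log N)^2)$ bit operations. It uses no advice or preprocessing.
2. For large $N$ the Schreier graph of $G_N$ is simple. In particular, the generating involutions act as perfect matchings.
3. For every matrix polynomial $p$, we have $\|\pi^0_{G_N}(p)\|\to\|\lambda(p)\|$. If $p$ is self-adjoint, the spectrum of $\pi^0_{G_N}(p)$ converges to that of $\lambda(p)$ in Hausdorff distance. The convergence is uniform over $p$ of bounded degree, coefficient dimension and coefficient norm.

This implies the main theorem of [OW]. The whole graph can now be printed in time $O(N\log N(\log\log N)^2)$.

**Corollary 2.** The following are strongly explicit, with the query time above.

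- For every $d\ge3$ and every large $N$ with $dN$ even, a simple $d$-regular graph on $N$ vertices whose nontrivial eigenvalues have modulus at most $2\sqrt{d-1}+o(1)$.
- For every finite connected graph, $N$-lifts whose new spectrum converges to the spectrum of its universal cover.
- For every MPL graph $\mathfrak X$, $o(1)$-near fully $\mathfrak X$-Ramanujan graphs, in the sense of [OW].

For these, take $p$ to be, respectively, the sum of the letters, the matrix bouquet of the base graph [OW, §2], and a polynomial defining $\mathfrak X$.

The result is asymptotic. We give no rate for the $o(1)$, the implicit thresholds are enormous, and the graphs are not claimed to be exactly Ramanujan.

### The idea

A lift by $\mathbb F_2^m$ contributes $2^m-1$ signings, far too many to check. Theorem 6 gives a formula that makes all of them good without checking, provided the graph being lifted is good and has a large abelian symmetry group $H=H_1\oplus\dots\oplus H_t$.

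In the Fourier basis of $H$, a frequency $(y_1,\dots,y_t)$ acts as a seed for pseudorandom signs, and most values of each $y_j$ are good. Our lift shifts $y_j$ on a $1/t$ fraction of the edges. These shifts are too sparse to harm the good values. At a bad value, they lead so reliably to good values that those edges behave as if they led into infinite trees. Induction on $j$ then accounts for all edges.

Several ingredients are borrowed: repeated lifts of a small seed [BL, MOP], the small-bias construction of [AGHP], the reduction to probability measures [MdlS], the spectral control of small sets (compare [Ka]), and padding to an exact size [Al].

## 2. Preliminaries

Logarithms are to base 2. Let $B_R\subset\Gamma$ be the ball of radius $R$, so $|B_R|\le2d^R$.

A *$\Gamma$-graph* is a $\Gamma$-set on which no letter has a fixed point. An *edge* is a pair of arcs $(x,s),(sx,s^{-1})$. Let $[x,w]$ be the nonbacktracking path from $x$ to $wx$ given by the reduced word $w$. A vertex $x$ is *$R$-free* if $w\mapsto wx$ is injective on $B_R$.

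A *voltage* is a map $c:E(X)\to\mathbb F_2^m$. Let $c(x,w)$ be its sum along $[x,w]$. The *lift* $X\times_c\mathbb F_2^m$ has the action $w(x,z)=(wx,z+c(x,w))$. Lifts of simple graphs are simple, and lifts of $R$-free vertices are $R$-free.

For $\sigma:E(X)\to\mathbb F_2$, put $\pi_{X,\sigma}(w)\delta_x=(-1)^{\sigma(x,w)}\delta_{wx}$. The Fourier transform gives
$$\pi^0_{X\times_c\mathbb F_2^m}\cong\pi^0_X\oplus\bigoplus_{\zeta\ne0}\pi_{X,\zeta\cdot c}.\tag{1}$$

A *measure* means a finitely supported symmetric probability measure $\mu$ on $\Gamma$, and $\mu^k$ is its convolution power. We usually suppress the index of a sequence of graphs.

**Lemma 3.** For a sequence of finite $\Gamma$-graphs $X$, the following are equivalent.

(a) $\limsup\|\pi^0_X(\mu)\|\le\|\lambda(\mu)\|$ for every measure $\mu$.

(b) For each $R$, eventually
$$\|\pi_X^0(1_U)\|\le2(R+1)^2|U|^{1/2}\quad\text{for all }U\subset B_R.\tag{2}$$

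(c) $\limsup\|\pi^0_X(p)\|\le\|\lambda(p)\|$ for every matrix polynomial $p$.

We call such a sequence **good**.

*Proof.* Haagerup's inequality [Ha] gives $\|\lambda(f)\|\le(R+1)^2\|f\|_2$ for $f$ supported in $B_R$. Its proof also covers involutions. For $f$ supported on words of length $n$, split $f*\xi$ into $n+1$ parts according to the number of cancelled letters. By Cauchy–Schwarz each part has norm at most $\|f\|_2\|\xi\|_2$.

Applying (a) to $|U|^{-2}1_{U^{-1}}*1_U$ now gives (b). Clearly (c) implies (a).

Suppose (2) holds, and let $f\ge0$ on $B_R$ have values $f_1\ge f_2\ge\cdots$. Decomposing $f$ into level sets gives
$$\|\pi^0_X(f)\|\le2(R+1)^2\sum_if_i(\sqrt i-\sqrt{i-1})\le2(R+1)^2(1+\ln|B_R|)^{1/2}\|f\|_2 .$$
If $p$ has degree at most $R$, each of its $r^2$ entries splits into four nonnegative functions of $\ell^2$ norm at most $\|\lambda(p)\|$. Hence $\|\pi^0_X(p)\|\le O(r^2(R+1)^3)\|\lambda(p)\|$. Apply this to $(p^*p)^k$, take the limit superior and $2k$-th roots, and let $k\to\infty$. This gives (c). ∎

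Write $P^\perp=1-P$.

**Lemma 4.** Let $A$ be a self-adjoint contraction and $P$ an orthogonal projection. Let $0<\theta\le1$, $M\ge1$, and let $k\ge1$ be an integer. If $\|P^\perp AP^\perp\|\le\theta$ and $\|PA^bP\|\le M\theta^b$ for $0\le b\le k$, then
$$\|A\|\le\theta\,\big(M(k+1)^2\theta^{-2}\big)^{1/k}.$$

*Proof.* Insert $P+P^\perp$ in all $k+1$ positions of $A^k$, and group terms by the first and last $P$:
$$A^k=(P^\perp AP^\perp)^k+\sum_{i+b+i'=k}(P^\perp A)^i\,PA^bP\,(AP^\perp)^{i'}.$$
Since $\|(P^\perp A)^i\|\le\theta^{i-1}$, each term has norm at most $M\theta^{k-2}$. There are at most $(k+1)^2$ terms. ∎

A *representation over $X$* is a unitary representation $\pi$ on a Hilbert space $\bigoplus_{x\in X}\mathcal H_x$ with $\pi(w)\mathcal H_x=\mathcal H_{wx}$. For $T\subset X$, let $P_T$ project onto $\bigoplus_{x\in T}\mathcal H_x$. The next lemma says that small sets can be ignored, whatever the dimensions of the $\mathcal H_x$.

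**Lemma 5.** For $0<\theta<1$ there is a function $\epsilon_\theta(\delta)$, tending to $0$ as $\delta\to0$, with the following property. Let $\mu$ be a measure with $\|\pi_X^0(\mu)\|\le\theta$, and let $|T|\le\delta|X|$. Let $A=D\pi(\mu)D$, where $\pi$ is a representation over $X$ and $D$ is an orthogonal projection preserving each $\mathcal H_x$. Then
$$\|A\|\le\max\big(\theta,\|P_T^\perp AP_T^\perp\|\big)+\epsilon_\theta(\delta).$$

*Proof.* We have $\|(A\xi)_x\|\le\sum_w\mu(w)\|\xi_{w^{-1}x}\|$. Iterating, and then separating off the constants, gives
$$\|P_TA^bP_T\|\le\|1_T\,\pi_X(\mu)^b\,1_T\|\le\theta^b+\delta.$$
For $\delta\le\theta$, apply Lemma 4 with the displayed maximum in place of $\theta$, with $M=2$ and $k=\lfloor\log\delta/\log\theta\rfloor$. For $\delta>\theta$, put $\epsilon_\theta(\delta)=1$. ∎

## 3. An explicit lift that preserves goodness

### 3.1 The construction

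The input consists of a finite $\Gamma$-graph $W$, a lift $V=W\times_c\mathbb F_2^g$, an integer $m\ge1$, and a power of two $t\ge4$. Put
$$L=t^2,\qquad a=\lceil\log(d|W|(g+m))\rceil+t^3,\qquad\mathbb K=\mathbb F_{2^a},$$
and assume
$$g\ge t^{t+4}a.\tag{3}$$

Fix an $\mathbb F_2$-basis of $\mathbb K$, and let $\phi:\mathbb K\to\mathbb F_2$ be the first coordinate. Number the vertices of $W$ and orient each edge from its smaller end. Edges of lifts inherit this orientation. Encoding an edge by its tail and letter gives an injection $\iota:E(W)\to\mathbb K$.

By (3) we can split the coordinates as $\mathbb F_2^g=H_0\oplus H_1\oplus\dots\oplus H_t$ with
$$\dim H_0=3La,\qquad\dim H_j=t^{j+3}a\quad(1\le j<t),\qquad\dim H_t\ge t^{t+3}a.$$
Put $H=H_1\oplus\dots\oplus H_t$, and let $X=W\times H_0$ be the lift given by the $H_0$-component of $c$. Then $V=X\times H$ is a lift of $X$. Write $c_e\in H$ for its voltage on an edge $e$ of $X$. Summing the dimensions gives
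$$\log\big(|X||H_1|\cdots|H_{j-1}|\big)\le(2/t)\dim H_j\qquad(1\le j\le t).\tag{4}$$

Identify $H_0$ linearly with the triples of polynomials of degree less than $L$ over $\mathbb K$. If an edge $e$ of $X$ lies over $\bar e\in E(W)$ and has tail $(v,h_0)$, define its *label* by
$$(\alpha_e,\beta_e,\kappa_e)=h_0(\iota(\bar e))\in\mathbb K^3.$$
The first $\log t$ bits of $\kappa_e$ define the *class* $j_e\in\{1,\dots,t\}$.

Read a vector in $H_j$ ($j\ge1$) or in $\mathbb F_2^m$ as the coefficient list of a polynomial over $\mathbb F_2$. Consider the edge of $V$ over $e$ whose tail has $H$-coordinate $(h_1,\dots,h_t)$. Give it the voltage
$$c'=\Big(\phi\big(\beta_e\,\alpha_e^{\,i}\,h_{j_e}(\alpha_e)\big)\Big)_{0\le i<m}\in\mathbb F_2^m.\tag{5}$$
Given the edge, (5) takes $O(g+m)$ operations in $\mathbb K$ to evaluate.

**Theorem 6.** Consider a sequence of inputs satisfying (3), with $t\to\infty$. Suppose the proportion of $L$-free vertices of $W$ tends to $1$. If $V$ is good, then $V\times_{c'}\mathbb F_2^m$ is good.

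The rest of this section proves Theorem 6. Fix a measure $\mu$ supported in $B_R$, where $R\ge1$. If $\|\lambda(\mu)\|=1$ there is nothing to prove, so fix $\theta$ with $\|\lambda(\mu)\|<\theta<1$.

Eventually $R\le L$ and $\|\pi_V^0(\mu)\|\le\theta$. The same bound then holds for the quotients $X$ and $X\times H_j$ of $V$. By (1), it suffices to show
$$\|\pi_{V,\zeta\cdot c'}(\mu)\|\le\theta+o(1)\qquad(0\ne\zeta\in\mathbb F_2^m).\tag{6}$$
Every $o(1)$ below is uniform in $\zeta$, in $j$, and in the frequencies.

### 3.2 The Fourier picture

Fix $\zeta\ne0$. Define $\gamma_e\in H_{j_e}$ by
$$\gamma_e\cdot h=\phi\big(\beta_e\,\zeta(\alpha_e)\,h(\alpha_e)\big)\qquad(h\in H_{j_e}).$$
The representation in (6) acts on $\ell^2(X)\otimes\ell^2(H)$. Crossing $e$ forwards applies the unitary $u_e:\delta_h\mapsto(-1)^{\gamma_e\cdot h}\delta_{h+c_e}$ to the second factor. Crossing backwards applies $u_e^{-1}$. In the orthonormal basis of characters $\chi_{\mathbf y}$, $\mathbf y=(y_1,\dots,y_t)\in H$,
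$$u_e\chi_{\mathbf y}=(-1)^{(\mathbf y+\gamma_e)\cdot c_e}\,\chi_{\mathbf y+\gamma_e}.\tag{7}$$
Thus an edge of class $j$ changes only $y_j$.

Call $x\in X$ *regular* if it lies over an $L$-free vertex of $W$. For $w\in B_L$, let $I_j(w)$ be the set of regular $x$ for which $[x,w]$ contains an edge of class $j$. Let $\gamma_j(x,w)$ be the sum of $\gamma_e$ over those edges.

Fix an $L$-free $v\in W$ and choose $h_0\in H_0$ uniformly. The labels along $[(v,h_0),w]$ have the form $(h_0+b_i)(\iota_i)$. Here the $b_i$ do not depend on $h_0$, and the $\iota_i$ are at most $L$ distinct points. By interpolation, these labels are independent and uniform. In particular,
$$|I_j(w)|\le|w|\,|X|/t.\tag{8}$$

Put $\eta=2^{-t^3}$. For $0\ne h\in H_j$ and uniform $\alpha,\beta\in\mathbb K$,
$$\mathbb E(-1)^{\phi(\beta\zeta(\alpha)h(\alpha))}=\Pr[\zeta(\alpha)h(\alpha)=0]\le(g+m)2^{-a}\le\eta.$$
Conditioning on $v$ and on the classes along the path, we obtain
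$$0\le\frac1{|X|}\sum_{x\in I_j(w)}(-1)^{h\cdot\gamma_j(x,w)}\le\eta.\tag{9}$$

**Lemma 7.** Every $\mathcal E\subset H_j$ of density at most $\eta$ has a total order $\preceq$ with the following property. For $y\in\mathcal E$, let $Z_y\subset X$ consist of the nonregular vertices, together with all $x$ such that, for some $w\in B_L$,
$$x\in I_j(w),\qquad y+\gamma_j(x,w)\in\mathcal E,\qquad y\preceq y+\gamma_j(x,w).$$
Then $|Z_y|=o(|X|)$, uniformly in $\mathcal E$ and $y$.

*Proof.* For nonempty $F\subset\mathcal E$ and $w\in B_L$, Parseval's identity and (9) give
$$\frac1{|F|}\sum_{y\in F}\frac{\#\{x\in I_j(w):y+\gamma_j(x,w)\in F\}}{|X|}\le\frac{|F|}{|H_j|}+\eta\le2\eta .$$
Sum over $w$. For some $y\in F$, the union over $w$ of the displayed sets has density at most $2\eta|B_L|\le4\cdot2^{-t^3}d^{t^2}=o(1)$.

Start with $F=\mathcal E$. Declare such a $y$ to be the least element of $F$, remove it, and repeat. The nonregular vertices add density $o(1)$ by hypothesis. ∎

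### 3.3 Hybrids

For $0\le j\le t$, form a $\Gamma$-graph $\Omega_j$ as follows. Its *core* consists of all vertices of $X$ and all edges of class at most $j$. For each arc $(x,s)$ of an omitted edge, attach at $x$ a new copy of the branch of the Cayley tree that begins with $s$.

Thus the vertices are the pairs $\omega=(x,w)$ such that $w=1$ or the first edge of $[x,w]$ has class greater than $j$. Call $x$ the *root* and $|w|$ the *depth* of $\omega$. The map $\omega\mapsto\bar\omega=wx$ is an equivariant map to $X$. As sets of vertices, $\Omega_j\subset\Omega_{j-1}$.

Let $\pi_j$ act on $\ell^2(\Omega_j)\otimes\ell^2(H)$ by moving along $\Omega_j$, applying $u_e^{\pm1}$ on core edges and the identity on all other edges. This is a representation over $X$. Put $A_j=\pi_j(\mu)$.

The graph $\Omega_0$ is a disjoint union of Cayley trees, so $\|A_0\|\le\theta$. The operator $A_t$ is the one in (6).

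We now fix $j\ge1$ and compare $A_j$ with $A_{j-1}$. Both representations preserve $y_{j+1},\dots,y_t$, so we fix these coordinates arbitrarily. Basis vectors are then indexed by $(\omega,y_{<j},y)$, where $y=y_j$.

### 3.4 Most frequencies are good

Define $\tilde\pi$ like $\pi_j$, but with $\gamma_e$ replaced by $0$ in (7) on the edges of class $j$. It preserves $y$, so $\tilde A=\tilde\pi(\mu)$ splits as $\bigoplus_{y\in H_j}\tilde A_y$.

In each block, let $\Pi$ project onto the basis vectors of depth at most $R$. Its rank is at most
$$Q=|B_R||X||H_1|\cdots|H_{j-1}|.$$
A path of length at most $R$ starting at depth greater than $R$ stays in its branch. Hence $\Pi^\perp\tilde A_y\Pi^\perp$ is a direct sum of compressions of $\lambda(\mu)$, and
$$\|\Pi^\perp\tilde A_y\Pi^\perp\|\le\theta\qquad\text{for all }y.\tag{10}$$

Consider the diagonal entry of $\tilde\pi(w)$ at $(\omega,y_{<j},y)$. It vanishes unless $w\omega=\omega$. In that case the path crosses each non-core edge an even number of times. So the entry is $(-1)^{y\cdot z}$ times a number in $\{0,\pm1\}$ independent of $y$, where $z$ is the $H_j$-component of the total voltage along $[\bar\omega,w]$.

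The average of this entry over $y$ therefore vanishes unless $w$ fixes the vertex $(\bar\omega,0)$ of $X\times H_j$. The $\mu^{2b}$-probability of fixing a given vertex of that graph is at most $\theta^{2b}+|H_j|^{-1}$. Thus
$$\mathbb E_y\operatorname{tr}(\Pi\tilde A_y^{2b}\Pi)\le Q\,(\theta^{2b}+|H_j|^{-1}).$$

Let $k_j$ be the largest integer with $\theta^{2k_j}\ge|H_j|^{-1}$, and put $M^2=2(k_j+1)Q/\eta$. Define
$$\mathcal E=\Big\{y\in H_j:\ \sum_{b=0}^{k_j}\theta^{-2b}\operatorname{tr}(\Pi\tilde A_y^{2b}\Pi)>M^2\Big\}.$$
By Markov's inequality, $\mathcal E$ has density at most $\eta$. For $y\notin\mathcal E$ and $b\le k_j$,
$$\|\Pi\tilde A_y^b\Pi\|\le\|\tilde A_y^b\Pi\|_{\rm HS}\le M\theta^b.$$
We have $k_j\asymp_\theta\dim H_j\ge t^4$, so (4) gives $\log M=o(k_j)$. Lemma 4 and (10) yield
$$\|\tilde A_y\|\le\theta+o(1)\qquad(y\notin\mathcal E).\tag{11}$$

### 3.5 Isolating the bad frequencies

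Apply Lemma 7 to $\mathcal E$. Let $P$ project onto the basis vectors $(\omega,y_{<j},y)$ with $\omega\in\Omega_j$ and
$$y\in\mathcal E,\qquad\operatorname{depth}(\omega)\le R,\qquad\operatorname{root}(\omega)\notin Z_y .$$

**Claim A.** $\|P^\perp A_jP^\perp\|\le\theta+o(1)$.

*Proof.* Let $T\subset X$ be the union of the nonregular vertices and the sets $I_j(w)$, $w\in B_R$. By (8), it has density $o(1)$. A path of length at most $R$ starting over $X\setminus T$ uses no core edge of class $j$, so $A_jP_T^\perp=\tilde AP_T^\perp$. By Lemma 5, it suffices to prove the claimed bound for $P^\perp\tilde AP^\perp$.

This operator is block diagonal in $y$. The blocks with $y\notin\mathcal E$ are bounded by (11).

For a block with $y\in\mathcal E$, apply Lemma 5 again, now to the set $B_RZ_y$, which has density $o(1)$. Every vertex of depth at most $R$ with root in $Z_y$ lies over this set. So every basis vector that survives both $P^\perp$ and $P_{B_RZ_y}^\perp$ has depth greater than $R$, and (10) applies. ∎

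Since $\Omega_j\subset\Omega_{j-1}$, we may also regard $P$ as a projection on the space of $\pi_{j-1}$.

**Claim B.** $PA_j^bP=PA_{j-1}^bP$ for $0\le b\le L/R$.

*Proof.* We show $P\pi_j(w)P=P\pi_{j-1}(w)P$ for every $w\in B_L$. Let $\omega,\omega'\in\Omega_j$ have roots $x,x'$.

A nonbacktracking path that enters a branch from the core never leaves that branch. Hence the nonbacktracking paths from $\omega$ to $\omega'$ in $\Omega_{j-1}$ are exactly those in $\Omega_j$ that use no core edge of class $j$. These contribute equally to the two sides.

Now take a nonbacktracking path of length at most $L$ from $\omega$ to $\omega'$ in $\Omega_j$ that does use such an edge. Its part in the core is a path $[x,w']$ ending at $x'$, with $w'\in B_L$. It changes $y$ to $y'=y+\gamma_j(x,w')$. It contributes nothing unless both $y$ and $y'$ lie in $\mathcal E$.

If $y\preceq y'$, then $x\in Z_y$. If $y'\preceq y$, the reversed path shows $x'\in Z_{y'}$. In either case $P$ kills the contribution. ∎

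### 3.6 Completing the induction

Choose $\theta'=\theta+o(1)$, with $\theta\le\theta'\le1$, that bounds the norm in Claim A for all $j$ and all fixed coordinates. Put $\theta_j=\max(\theta',\|A_j\|)$ and $k=\lfloor t^2/R\rfloor$. The two claims and Lemma 4, with $M=1$, give
$$\theta_j\le\theta_{j-1}\big((k+1)^2\theta^{-2}\big)^{1/k}.$$
The error in Claim A enters only through the maximum, so it does not accumulate. Since $\theta_0=\theta'$,
$$\|A_t\|\le\theta'\big((k+1)^2\theta^{-2}\big)^{t/k}=\theta+o(1).$$
This proves (6), and with it Theorem 6. ∎

## 4. Small seeds exist

Put $\rho=\lfloor\frac18\log_dn\rfloor$. An *$(n,g)$-seed* is a $\Gamma$-graph $W$ on $n$ vertices with a voltage $c:E(W)\to\mathbb F_2^g$ such that:

- all but at most $\sqrt n$ vertices of $W$ are $\rho$-free;
- $W\times_c\mathbb F_2^g$ is simple.

**Proposition 8.** Let $n\to\infty$ through even integers, with $\log n=o(g)$ and $g=o(n)$. For large $n$ there are $(n,g)$-seeds whose lifts form a good sequence.

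The trace estimate in Step 2 is a variant of the random-signing estimates in [MOP, OW, JMOPT]. We include a proof.

*Proof.* **Step 1: the base.** Choose $W$ at random as in the Bordenave–Collins theorem. Exposing the path $[x,w]$ edge by edge gives $\Pr[wx=x]=O(\rho^2/n)$ for $1\ne w\in B_{2\rho}$. So the expected number of vertices that are not $\rho$-free is $O(\rho^2n^{1/4})$. The probability that no letter has a fixed point tends to $\exp(-d_2)>0$.

Diagonalizing over rational measures, we can therefore fix a good sequence of $\Gamma$-graphs $W$ satisfying the first seed condition.

**Step 2: at least half of all signings are good.** Fix a measure $\mu$ supported in $B_R$, a number $\theta\in(\|\lambda(\mu)\|,1)$, and $\varepsilon>0$. Let $T$ be the set of vertices within distance $R$ of a vertex that is not $\rho$-free. For uniform $\sigma:E(W)\to\mathbb F_2$, put $A_\sigma=P_T^\perp\pi_{W,\sigma}(\mu)P_T^\perp$.

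Let $k=2\lceil C\log n\rceil$, where $C$ is a constant. Expanding the trace gives
$$\mathbb E\operatorname{tr}A_\sigma^k\le\sum_x\mu^k(\mathcal W_x).$$
Here $\mathcal W_x$ consists of the $w\in B_{kR}$ for which $[x,w]$ is closed, visits only $\rho$-free vertices, and uses every edge an even number of times.

Cut such a path into at most $K=\lceil kR/\rho\rceil=O(1)$ pieces of length at most $\rho$. Each piece is a simple path. Two pieces that meet lie in the tree around a common $\rho$-free vertex, so their intersection is a single subpath. A vertex of degree at least three in the traced subgraph is an endpoint of one of these intersections. There are therefore at most $K^2$ such vertices.

Now cut the original path at every visit to one of these vertices or to $x$. Each vertex is visited at most once per piece, so we get $l\le K(K^2+1)$ segments. Their interior vertices have degree two, so any two segments are edge-disjoint or equal up to reversal. Since every edge is used an even number of times, the segments can be paired. Thus $w=u_1\cdots u_l$ without cancellation, and the factors come in pairs that are equal or mutually inverse.

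Define
$$F(u)=\sum_{i=0}^k\ \sum_{v,v'\in B_R}\theta^{-i}\mu^i(vuv').$$
Then $F(u^{-1})=F(u)$. Also $\|F\|_2\le(k+1)|B_R|^2$, because $\|\mu^i\|_2\le\theta^i$. We claim that
$$\mu^k(u_1\cdots u_l)\le\theta^kF(u_1)\cdots F(u_l).\tag{12}$$

For $l=0$ this is clear. Otherwise, suppose $w_1\cdots w_k=u_1\cdots u_l$ with all $w_i\in B_R$. For $0<r<l$, let $i_r$ be the first index at which the reduced form of $w_1\cdots w_{i_r}$ begins with $u_1\cdots u_r$. This product then equals $u_1\cdots u_rv_r$ with $v_r\in B_R$.

Put $i_0=0$, $i_l=k$ and $v_0=v_l=1$. The $i_r$ are nondecreasing, and $w_{i_{r-1}+1}\cdots w_{i_r}=v_{r-1}^{-1}u_rv_r$. A union bound over the $i_r$ and $v_r$ proves (12).

Sum (12) over the $O(1)$ choices of $l$, pairing and orientations. Each pair contributes at most $\|F\|_2^2$, so
$$\mathbb E\|A_\sigma\|^k\le n\,k^{O(1)}\theta^k.$$
Taking $C$ large and then $n$ large, we get $\|A_\sigma\|\le\theta+\varepsilon$ for at least half of all $\sigma$.

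**Step 3: the lift.** Fix a small $\delta>0$. By concentration of measure on the Hamming cube, all but a $2^{-\Omega(n)}$ fraction of signings $\sigma'$ differ from one of these $\sigma$ on at most $\delta n$ edges.

Apply Lemma 5 to the union of $T$ and the $R$-neighbourhood of those edges. This set has density at most $2\delta|B_R|+o(1)$. For small enough $\delta$ we get $\|\pi_{W,\sigma'}(\mu)\|\le\theta+2\varepsilon$.

Finally, choose $c$ uniformly. Each $\zeta\cdot c$ with $\zeta\neq0$ is a uniform signing, and there are only $2^{o(n)}$ of them. By (1), the lift satisfies $\|\pi^0(\mu)\|\le\theta+2\varepsilon$ with probability $1-o(1)$.

The lift is simple unless two parallel edges receive the same voltage, which has probability $O(n2^{-g})=o(1)$. A second diagonalization finishes the proof. ∎

## 5. Proof of Theorem 1

We may assume $N$ is large. For the finitely many $N$ at which a step below cannot be carried out, use any fixed action.

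Put $\ell_1=\lceil\log N\rceil$, $\ell_2=\lceil\log\ell_1\rceil$ and $\ell_3=\lceil\log\ell_2\rceil$. Let $q$ be the largest integer with $2^q\le N/\ell_3^3$. Set
$$n=2\lfloor N/2^{q+1}\rfloor,\qquad m_1=\ell_3^2,\qquad m_2=\ell_2^2,\qquad m_3=q-m_1-m_2.$$
Then $n=\Theta(\ell_3^3)$ and $0\le N-n2^q<2^{q+1}$. Let $t$ be the largest power of two with $t^3\le\log n$.

### 5.1 Finding the seed

The *score* of an $(n,m_1)$-seed is the largest $R\le\log\log n$ such that its lift satisfies (2) at every radius up to $R$. Enumerate all seeds and take the first one of maximal score. Call its base $X_0$ and its lift $X_1$.

By Proposition 8 and Lemma 3, the maximal score tends to infinity. By Lemma 3 again, $X_1$ is good.

There are $2^{O(n^2)}$ candidates. Computing one score takes $2^{O(n)}$ exact positive-semidefiniteness tests on rational matrices of size $2^{O(n)}$. Since $n^2=O(\ell_3^6)=o(\ell_2)$, the whole search takes time $(\log N)^{o(1)}$. We simply repeat it at every query.

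### 5.2 Two explicit lifts

Apply the construction of Section 3 twice.

- With $(W,V,g,m)=(X_0,X_1,m_1,m_2)$, it gives $X_2=X_1\times\mathbb F_2^{m_2}$. Here $a=O(\ell_3)$ and $g=\ell_3^2$.
- With $(W,V,g,m)=(X_1,X_2,m_2,m_3)$, it gives $X_3=X_2\times\mathbb F_2^{m_3}$. Here $a=O(\ell_2)$ and $g=\ell_2^2$.

We have $t\to\infty$ and $t^{t+4}=\ell_3^{o(1)}$, so (3) holds both times. Also $L=t^2\le\rho$, so almost all vertices of $X_0$ and $X_1$ are $L$-free. By Theorem 6, $X_2$ and then $X_3$ are good. The graph $X_3$ is simple and has $n2^q$ vertices.

To apply a letter to a vertex $(x,z_1,z_2,z_3)$, first find the corresponding edge of $X_1$ from the seed. Formula (5) then gives the edge of $X_2$, and a second use gives the edge of $X_3$.

This takes $O(\ell_1)$ operations in fields of degree $O(\ell_2)$ over $\mathbb F_2$, hence $O(\ell_1\ell_2^2)$ bit operations. An irreducible polynomial of degree $a$ over $\mathbb F_2$ can be found deterministically in time poly($a$) [Sh], which is negligible.

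### 5.3 Exactly N vertices

For each of the $d_1+d_2$ generators $s$, choose two $s$-edges of $X_0$ with $\rho$-free endpoints. Choose them so that all chosen edges are at pairwise distance greater than $\rho$. A greedy choice works, because it excludes only $O(\sqrt n)$ vertices.

Call the lifts of these edges to $X_3$ *marked*. For each $s$ there are $2^{q+1}$ marked edges. Number them by the chosen edge below them and the $q$-bit fibre coordinate of their tail.

Add new vertices $v_1,\dots,v_{N-n2^q}$ as follows.

- If $s$ has infinite order, replace the $i$-th marked $s$-edge $x\to sx$ by $x\to v_i\to sx$, for each new vertex $v_i$.
- If $s$ is an involution, the number of new vertices is even. Replace the $i$-th marked $s$-edge $\{x,sx\}$ by $\{x,v_{2i-1}\}$ and $\{sx,v_{2i}\}$, for each new pair.

The result is $G_N$. A query to $G_N$ needs $O(1)$ queries to $X_3$ and elementary index arithmetic. This proves part 1 of Theorem 1.

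We claim that
$$\text{no }w\in B_\rho\setminus\{1\}\text{ maps a new vertex to a new vertex.}\tag{13}$$
A shortest counterexample has length at least two and only old interior vertices. Replace its first and last edges by the marked edges they came from, and project to $X_0$. We get a nonbacktracking path of length at most $\rho$, starting at a $\rho$-free vertex, whose first and last edges are chosen edges. These two edges are distinct by freeness, which contradicts their separation.

In particular, $G_N$ is simple. This proves part 2.

Next we show that $G_N$ is good. Fix $\mu$ supported in $B_R$ and $\theta\in(\|\lambda(\mu)\|,1)$. Let $J$ project onto the constants, and put $A=\pi_{G_N}(\mu)-J$. Let $T$ be the $R$-neighbourhood of the new vertices, which has density $O(1/n)$.

Outside $T$, the entries of $\pi_{G_N}(\mu)$ and $\pi_{X_3}(\mu)$ agree. The two projections onto the constants differ there by $O(1/n)$ in norm. So eventually
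$$\|P_T^\perp AP_T^\perp\|\le\|\pi^0_{X_3}(\mu)\|+O(1/n)\le\theta.$$

If $(b+2)R\le\rho$, then (13) shows that $P_T\pi_{G_N}(\mu)^bP_T$ is a direct sum of compressions of $\lambda(\mu)^b$. Hence $\|P_TA^bP_T\|\le\theta^b+O(1/n)$. Lemma 4, with $M=2$ and $k\to\infty$ slowly enough, gives $\|A\|\le\theta+o(1)$.

### 5.4 The whole spectrum

By Lemma 3, $\limsup\|\pi^0_{G_N}(p)\|\le\|\lambda(p)\|$ for every matrix polynomial $p$.

For the reverse inequality, note that $G_N$ has a $\lfloor\rho/2\rfloor$-free vertex. Any new vertex is one, by (13). If there are none, take a lift of a $\rho$-free vertex of $X_0$.

Copy any fixed finitely supported unit vector $\xi\in\ell^2(\Gamma)\otimes\mathbb C^r$ to the neighbourhood of this vertex. For large $N$, its image under $\pi_{G_N}(p)$ has norm $\|\lambda(p)\xi\|$, while its component along the constants is $O(N^{-1/2})$. Therefore $\|\pi^0_{G_N}(p)\|\to\|\lambda(p)\|$.

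Let $p$ be self-adjoint. Applying this convergence to polynomials in $p$, and approximating uniformly, gives
$$\|\psi(\pi^0_{G_N}(p))\|\to\|\psi(\lambda(p))\|\qquad\text{for every continuous }\psi:\mathbb R\to\mathbb R.$$
Taking $\psi$ to be the distance to $\operatorname{spec}\lambda(p)$ gives one half of Hausdorff convergence. Taking bump functions at the points of a finite net of $\operatorname{spec}\lambda(p)$ gives the other.

Finally, norms and self-adjoint spectra are 1-Lipschitz in $p$ for the norm $\sum_w\|a_w\|$. Compactness gives the uniformity asserted in part 3. ∎
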